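\documentclass[reqno,11pt,centertags]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cL}{{\mathcal{L}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Capa}{\operatorname{Cap}}
\renewcommand{\d}{\mathrm{d}}

\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{Best Polynomial Approximation on Arbitrary Continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a sufficiently regular continuum, a Faber series is approximated by polynomials at the rate $n^{-\alpha}$ exactly when the Taylor series with the same coefficients is. We determine what remains of this principle when nothing is assumed about the boundary. For every continuum and every $\alpha>0$ we find the exact order of approximation of the corresponding H\"older class in terms of Green's functions. The principle holds on all continua if and only if $\alpha>1$. The worst possible loss is $\log\log n$ for $\alpha=1$, is $(\log n)^{1-\alpha}$ for $\gamma<\alpha<1$, and is infinite for $\alpha<\gamma$, where $\gamma$ is the Carleson--Jones exponent. For a single function with regularly and rapidly decaying coefficients the error is comparable to the norm of their Hankel matrix. On a circular arc the ratio of these two quantities is asymptotically the diagonal of Eichinger's reproducing kernel.
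\end{abstract}

\section{Introduction}
How well a function can be approximated by polynomials on a continuum $K\subset\C$ is one of the oldest questions of complex approximation theory. For the function $z^n$ it is the problem of Chebyshev polynomials. Widom \cite{Wid69} found their asymptotics for smooth curves. Circular arcs were treated by Eichinger \cite{Eic17}, who also computed the upper envelope of the polynomials bounded on the arc. Recently his results were extended to weights \cite{CERZ}, and the Chebyshev polynomials of analytic arcs were described in \cite{BERW}.

For general functions the classical tool is the Faber series, which transplants the problem to the unit disc; see K\"ovari \cite{Kov72}. Dyn'kin \cite{Dyn74} described in this way the functions that can be approximated at the rate $n^{-\alpha}$ on the so-called Faber domains, which include all domains of bounded rotation. The method needs the Faber operator to be bounded. For a general continuum it breaks down: by results of Pommerenke and Gaier, the Faber polynomials can grow like a power of $n$, even on a quasidisc \cite{Gai99}. Already for $z^n$ the best estimate that we know, due to Andrievskii \cite{And17}, leaves a gap of a factor $\log n$.

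In this paper $K$ is an arbitrary continuum with more than one point. We obtain:
\begin{itemize}
\item[(i)] the exact order of approximation of the H\"older classes on each $K$, and the exact order of its supremum over all $K$;
\item[(ii)] a description, valid on every $K$, of the functions that can be approximated at the rate $n^{-\alpha}$, $\alpha>1$, and a proof that this range cannot be enlarged.
\end{itemize}

We may assume that $\Omega=\overline\C\setminus K$ is connected. Let $\Psi$ map $\{|w|>1\}$ conformally onto $\Omega$, with $\Psi(\infty)=\infty$ and $\Psi'(\infty)=\Capa(K)$. Let $g=\log|\Psi^{-1}|$ be the Green's function, extended by zero to $K$, and for $t>0$ put
\[
\Gamma_t=\{g=t\},\qquad G_t=\{g<t\}.
\]
The Faber polynomials are defined by
\begin{align}\label{eq:faber}
\frac{w\Psi'(w)}{\Psi(w)-z}=\sum_{k\ge0}F_k(z)w^{-k},\qquad z\in K,\quad |w|>1,
\end{align}
and satisfy $F_k(\Psi(w))=w^k+O(1/w)$. Let $A(K)$ be the closure of the polynomials in the sup-norm $\|\cdot\|_K$. The Faber coefficients $a_k=a_k(f)$, $k\ge0$, of $f\in A(K)$ are the Fourier coefficients of $f(\Psi(e^{i\theta}))$. For $n\ge1$ set
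\[
E_n(f)=\min_{\deg P<n}\|f-P\|_K,\qquad
H_n(f)=\big\|(a_{n+j+k})_{j,k\ge0}\big\|_{\ell^2\to\ell^2}.
\]
By Nehari's theorem \cite{Neh57},
\begin{align}\label{eq:nehari}
H_n(f)=\min\{\|\sigma\|_{L^\infty(\T)}:\ \hat\sigma(k)=a_k\text{ for }k\ge n\},
\end{align}
so that $H_n(f)\le E_n(f)$. The numbers $H_n$ depend only on the coefficients, not on $K$. The condition $H_n=O(n^{-\alpha})$ says exactly that $\sum a_kw^k$ belongs to the H\"older--Zygmund class $\Lambda^\alpha$ of the disc. We therefore study
\[
\cE_n^\alpha(K)=\sup\{E_n(f):\ f\text{ a polynomial},\ H_k(f)\le k^{-\alpha}\text{ for all }k\ge1\}.
\]
The choice $f=n^{-\alpha}F_n$ shows that $\cE_n^\alpha(K)\ge n^{-\alpha}$. We write $g_G(\cdot,z)$ for the Green's function of a domain $G$ with pole at $z$.

\begin{theorem}\label{thm:order}
For every continuum $K$, every $\alpha>0$ and every $n\ge1$,
\begin{align}\label{eq:order}
\cE_n^\alpha(K)\asymp\sup_{z\in K}\int_{G_{1/n}\setminus K}|\nabla g_{G_{1/n}}(\zeta,z)|\,|\nabla g(\zeta)|\,g(\zeta)^{\alpha-1}\,\d A(\zeta),
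\end{align}
with constants depending only on $\alpha$. Both sides may be infinite.
\end{theorem}

Let $\Sigma$ be the class of univalent functions $w+O(1/w)$ in $\{|w|>1\}$. The Carleson--Jones exponent $\gamma$ \cite{CJ92} is the infimum of all $\beta$ for which
\begin{align}\label{def:gamma}
\int_0^{2\pi}|S'(re^{i\theta})|\,\d\theta\le C_\beta(r-1)^{-\beta},\qquad S\in\Sigma,\quad 1<r\le2.
\end{align}
It is positive, and the area theorem gives $\gamma\le1/2$. According to \cite{BIPS} it is smaller than $1/4$. Put
\[
\ell_\alpha(n)=\begin{cases}1,&\alpha>1,\\ \log\log n,&\alpha=1,\\ (\log n)^{1-\alpha},&\alpha<1.\end{cases}
\]

\begin{theorem}\label{thm:worst}
Let $n\ge3$. If $\alpha>\gamma$, then
\[
\sup_K\cE_n^\alpha(K)\asymp n^{-\alpha}\ell_\alpha(n),
\]
with constants depending only on $\alpha$, and there is a single continuum $K$ with
$\limsup_n n^\alpha\cE_n^\alpha(K)/\ell_\alpha(n)>0$. If $0<\alpha<\gamma$, then $\sup_K\cE_n^\alpha(K)=\infty$.
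\end{theorem}

\begin{corollary}\label{cor:classes}
Let $\alpha>\gamma$. If $\sum a_kw^k\in\Lambda^\alpha$, then $f=\sum a_kF_k$ converges uniformly on $K$ and $E_n(f)=O(n^{-\alpha}\ell_\alpha(n))$. The identity
\begin{align}\label{eq:classes}
\{f\in A(K):\ E_n(f)=O(n^{-\alpha})\}=\Big\{\sum a_kF_k:\ \sum a_kw^k\in\Lambda^\alpha\Big\}
\end{align}
holds if and only if the right side of \eqref{eq:order} is $O(n^{-\alpha})$. It holds for every continuum if and only if $\alpha>1$.
\end{corollary}

For a single function we have the following two-sided estimate.

\begin{theorem}\label{thm:hankel}
If $f=\sum a_kF_k$ converges uniformly on $K$, then
\[
H_n(f)\le E_n(f)\le C\sum_{j\ge0}2^jH_{2^jn}(f),\qquad n\ge1,
\]
where $C$ is an absolute constant.
\end{theorem}

Thus $E_n(f)\asymp H_n(f)$ on every continuum as soon as $H_{2n}(f)\le qH_n(f)$ for some $q<1/2$ and all $n$. On smooth regions the closeness of $E_n$ and $H_n$ is the basis of the Carath\'eodory--Fej\'er method \cite{Tre81,EG83}. The special case $f=F_n$ removes the logarithm from Andrievskii's estimate. In Section \ref{sec:appl} we also estimate the upper envelope, derive exact asymptotics of $E_n(f)$ on circular arcs, and extend Faber's theorem on projections to all continua.

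The proofs start from the duality of Rivlin and Shapiro \cite{RS61}. The Cauchy transform of an extremal measure is then estimated twice: outside $K$ by its decay at infinity, and inside a level curve by Carleson's embedding theorem. The worst continua are obtained by conformal welding. We do not decide the borderline case $\alpha=\gamma$.

\section{Best approximation and Green's functions}
The constants $C,c>0$ do not depend on $K$, $n$ or $f$. They may depend on the exponents $\alpha,\beta$ when these are present.

We use a standard fact on multipliers. If $m,m'\in L^2(\R)$, then the Fourier transform of $m$ has $L^1$ norm at most $C(\|m\|_2+\|m'\|_2)$. Hence multiplication of the $k$-th Fourier coefficient by $m(k/\lambda)$ is a superposition of rotations, and its norm on $L^1(\T)$ and $L^\infty(\T)$ has the same bound, for all $\lambda\ne0$.

Let $\chi$ be the tent function with support $[1/2,2]$ and $\chi(1)=1$, so that $\sum_{j\ge0}\chi(2^{-j}x)=1$ for $x\ge1$. Let $\rho$ be equal to $0$ on $(-\infty,1]$, equal to $1$ on $[2,\infty)$ and linear in between. The de la Vall\'ee Poussin multiplier $1-\rho(|k|/n)$ has norm at most $3$. By \eqref{eq:nehari},
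\begin{align}\label{eq:block}
\Big\|\sum_k\chi(k/N)a_kw^k\Big\|_{\T}\le CH_{\lceil N/2\rceil}.
\end{align}
Taking $N=2^jn$ and summing over $j$, we see that $H_n=O(n^{-\alpha})$ is equivalent to approximability at this rate on the disc, that is, to membership in $\Lambda^\alpha$.

For $h$ analytic in an annulus centred at $0$, let $\|h\|_s$ be the mean of $|h|$ over $|w|=e^s$, and let $\langle h\rangle$ be the constant Laurent coefficient. Given $t>0$ and $z\in G_t$, let $\varphi_z$ be a conformal map of $G_t$ onto $\D$ with $\varphi_z(z)=0$. It is analytic across $\Gamma_t$. Put $u_z=-\log|\varphi_z|=g_{G_t}(\cdot,z)$ and
\[
V_t(s,z)=\int_{\Gamma_s}|\nabla u_z|\,|\d\zeta|=\int_{\Gamma_s}\Big|\frac{\varphi_z'}{\varphi_z}\Big|\,|\d\zeta|,\qquad z\in K,\quad 0<s<t.
\]
By the coarea formula, the right side of \eqref{eq:order} equals
\[
J_n^\alpha=\sup_{z\in K}\int_0^{1/n}V_{1/n}(s,z)\,s^{\alpha-1}\,\d s.
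\]

\begin{lemma}\label{lem:carleson}
We have
\begin{align}\label{eq:V}
2\pi\le V_t(s,z)\le4\pi t/s.
\end{align}
If $\mu$ is a positive measure on $(0,t)$ and $F$ is analytic on $\overline{G_t}$, then
\begin{align}\label{eq:carleson}
\int\!\!\int_{\Gamma_s}|F|\,|\d\zeta|\,\d\mu(s)\le C\Big(\sup_{z\in K}\int V_t(s,z)\,\d\mu(s)\Big)\int_{\Gamma_t}|F|\,|\d\zeta|.
\end{align}
\end{lemma}
\begin{proof}
Let $z\in K$. The function $\varphi_z$ winds once along $\Gamma_s$, which gives the lower bound in \eqref{eq:V}. The function $U(\xi)=u_z(\Psi(e^\xi))$ is positive and harmonic in the strip $0<\Re\xi<t$ and vanishes for $\Re\xi=t$. Its mean over a period is linear in $\Re\xi$, and the slope is $-1$ by the same winding number. So
\begin{align}\label{eq:mean}
\frac1{2\pi}\int_0^{2\pi}U(s+i\theta)\,\d\theta=t-s.
\end{align}
Harnack's inequality gives $|\nabla U|\le2U/\min(s,t-s)$, and the upper bound in \eqref{eq:V} follows.

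Carleson's embedding theorem \cite[II.3.9 and VI.3.3]{Gar07} states that a positive measure $\tau$ on $\D$ satisfies
\[
\int|F|\,\d\tau\le C\|F\|_{H^1}\sup_{a\in\D}\int\frac{1-|a|^2}{|1-\bar aw|^2}\,\d\tau(w).
\]
We transplant it to $G_t$, treating $F\,\d\zeta$ as a differential. It gives \eqref{eq:carleson} with the bracket replaced by
\[
\sup_{a\in G_t}\int\!\!\int_{\Gamma_s}|\varphi_a'|\,|\d\zeta|\,\d\mu(s).
\]
For $a\in K$ we have $|\varphi_a'|\le|\nabla u_a|$. For $a$ in the ring domain $D=G_t\setminus K$, solving the Dirichlet problem in the variable $a$ gives
\[
u_a=v+\int_{\partial K}u_z\,\omega(a,\d z;D)\quad\text{on }D,\qquad v=g_D(\cdot,a),
\]
where $\omega$ is harmonic measure; the same identity is used in \cite{Eic17}. Hence
\[
|\varphi_a'|=e^{-u_a}|\nabla u_a|\le e^{-v}|\nabla v|+\int_{\partial K}|\nabla u_z|\,\omega(a,\d z;D).
\]
In the coordinate $\xi$ we have $v=-\sum_{k\in\Z}\log|b(\xi+2\pi ik)|$, where $b$ is a conformal map of the strip onto $\D$. Thus $e^{-v}|\nabla v|\le\sum_k|b'(\xi+2\pi ik)|$. So the integral of $e^{-v}|\nabla v|$ over $\Gamma_s$ is at most the length of $b(s+i\R)$. This is a circular arc or a segment in $\D$, of length at most $2\pi\le V_t(s,z)$. This proves \eqref{eq:carleson}.
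\end{proof}

Let $\mathcal M_n$ be the set of measures $\nu=\sum c_j\delta_{z_j}$ with finite support in $K$ and $\sum|c_j|\le1$ that annihilate all polynomials of degree less than $n$. By the theorems of Hahn--Banach and Carath\'eodory,
$E_n(f)=\max\{|\nu(f)|:\nu\in\mathcal M_n\}$; see \cite{RS61}. With $\nu\in\mathcal M_n$ we associate
\[
R(\zeta)=\sum_j\frac{c_j}{\zeta-z_j},\qquad h(w)=w\Psi'(w)R(\Psi(w))=\sum_{k\ge n}\nu(F_k)w^{-k}.
\]
Then $2\pi\|h\|_s=\int_{\Gamma_s}|R|\,|\d\zeta|$. Since $w^nh$ is analytic at infinity, $e^{ns}\|h\|_s$ is non-increasing in $s$.

\begin{lemma}\label{lem:key}
Let $\nu\in\mathcal M_n$. Then $\|h\|_s\le C/(ns)$ for $0<s\le1/n$, and
\[
\int_0^{1/n}\|h\|_s\,s^{\alpha-1}\,\d s\le CJ_n^\alpha.
\]
\end{lemma}
\begin{proof}
Let $t>0$. The function $F=R-\sum_jc_j\varphi_{z_j}'/\varphi_{z_j}$ is analytic on $\overline{G_t}$, and $\int_{\Gamma_t}|F|\,|\d\zeta|\le2\pi(\|h\|_t+1)$. By Lemma \ref{lem:carleson},
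\begin{align}\label{eq:key}
\int\|h\|_s\,\d\mu(s)\le C(1+\|h\|_t)\sup_{z\in K}\int V_t(s,z)\,\d\mu(s).
\end{align}
First take $t=M/n$ with $M>1$, and let $\mu$ be the unit mass at $1/n$. Since $\|h\|_t\le e^{1-M}\|h\|_{1/n}$, we get from \eqref{eq:V} that
\[
\|h\|_{1/n}\le CM+CMe^{1-M}\|h\|_{1/n}.
\]
Choosing the absolute constant $M$ large, we conclude that $\|h\|_{1/n}\le C$. Both assertions now follow from \eqref{eq:key} with $t=1/n$, the first with the help of \eqref{eq:V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hankel}]
Let $\nu\in\mathcal M_n$ and $h_k=\nu(F_k)$. The series $\nu(f)=\sum_{k\ge n}a_kh_k$ converges, and so do its de la Vall\'ee Poussin means. Hence
\[
\nu(f)=\sum_{j\ge0}\sum_{k\ge n}\chi(k/N_j)a_kh_k,\qquad N_j=2^jn.
\]
Only indices $k\ge n_j:=\max(n,N_j/2)$ occur in the $j$-th term. So we may replace $a_k$ there by $\hat\sigma(k)$, where $\|\sigma\|_\infty=H_{n_j}(f)$. The term then becomes the mean of $\sigma$ times $\sum_k\chi(k/N_j)h_ke^{-ik\theta}$. The last function arises from $h(e^{1/N_j+i\theta})$ by the multiplier $\chi(x)e^x$ with $x=k/N_j$. Therefore
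\begin{align}\label{eq:dyadic}
|\nu(f)|\le C\sum_{j\ge0}H_{n_j}(f)\,\|h\|_{1/N_j}.
\end{align}
By Lemma \ref{lem:key}, $\|h\|_{1/N_j}\le C2^j$, and the theorem follows.
\end{proof}

All our lower bounds come from the next lemma.

\begin{lemma}\label{lem:lower}
Let $1/2\le nt\le1$ and let $h$ be analytic on $\{1<|w|\le e^t\}$. Assume that $\|h\|_t\le1$ and that $|\langle(p\circ\Psi)h\rangle|\le\|p\|_K$ for all polynomials $p$. Then
\[
\int_0^{t/2}\|h\|_s\,s^{\alpha-1}\,\d s\le C\,\cE_n^\alpha(K).
\]
\end{lemma}
\begin{proof}
Write $h=\sum_{k\in\Z}h_kw^{-k}$. Consider a finite sum $\phi=\sum_{k\ge n}a_kw^k$, put $f=\sum a_kF_k$, and let $P$ be its best approximation of degree less than $n$. Then $(f-P)\circ\Psi=\phi+\eta$, where $\eta$ is analytic for $|w|>1$ and $O(w^{n-1})$ at infinity. By the maximum principle, $|\eta|\le e\,(E_n(f)+\|\phi\|_\T)$ on $|w|=e^t$. The two assumptions give
\begin{align}\label{eq:test}
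\Big|\sum a_kh_k\Big|=|\langle\phi h\rangle|\le4E_n(f)+3\|\phi\|_\T\le C\,\cE_n^\alpha(K)\sup_mm^\alpha H_m.
\end{align}
In the last step we used $\|\phi\|_\T\le Cn^{-\alpha}\sup_mm^\alpha H_m$, which follows from \eqref{eq:block}, and $n^{-\alpha}\le\cE_n^\alpha(K)$. By truncation, the resulting bound for $\sum a_kh_k$ extends to geometrically decaying sequences $(a_k)_{k\ge n}$.

Choose a measurable unimodular function $\sigma_s(\theta)$ with $\sigma_s(\theta)h(e^{s+i\theta})\ge0$. Then $\|h\|_s=\sum_k\hat\sigma_s(k)h_ke^{-ks}$. For $s\le t/2$ the functions $(1-\rho(x))e^{n(t-s)x}$ and their derivatives are bounded in $L^2(\R)$. Applying them as multipliers to $h(e^{t+i\theta})$, we get
\[
\Big|\sum_k(1-\rho(k/n))\,\hat\sigma_s(k)h_ke^{-ks}\Big|\le C\|h\|_t\le C.
\]
For $0<\delta<t/2$ it follows that
\[
\int_\delta^{t/2}\|h\|_s\,s^{\alpha-1}\,\d s\le Cn^{-\alpha}+\Big|\sum a_kh_k\Big|,\quad\text{where}\quad
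a_k=\rho(k/n)\int_\delta^{t/2}\hat\sigma_s(k)e^{-ks}s^{\alpha-1}\,\d s.
\]
For $k\ge m\ge1$ we have $\rho(k/n)e^{-ks}=e^{-ms}\rho(|k|/n)e^{-|k-m|s}$. The last two factors are multipliers of norm at most $4$ and $1$. So \eqref{eq:nehari} gives
\[
H_m\le4\int_0^\infty e^{-ms}s^{\alpha-1}\,\d s=Cm^{-\alpha}.
\]
It remains to apply \eqref{eq:test} and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Suppose that $H_k(f)\le k^{-\alpha}$ for all $k$. Since $\|h\|_s$ is non-increasing, the right side of \eqref{eq:dyadic} is at most $C\int_0^{1/n}\|h\|_ss^{\alpha-1}\d s$. By Lemma \ref{lem:key}, $\cE_n^\alpha(K)\le CJ_n^\alpha$.

Conversely, let $t=1/n$, $z\in K$, $\psi=\varphi_z\circ\Psi$ and $h=w\psi'/\psi$. Then $\|h\|_t=1$, $\langle(p\circ\Psi)h\rangle=p(z)$ and $2\pi\|h\|_s=V_t(s,z)$. Lemma \ref{lem:lower} bounds the part $s\le t/2$ of the integral in $J_n^\alpha$. By \eqref{eq:V} the rest is at most $Cn^{-\alpha}\le C\cE_n^\alpha(K)$.
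\end{proof}

\section{The worst continua}
The bound \eqref{eq:V} uses only that $u_z$ is positive. We first show that univalence improves it once $t/s$ exceeds $\log(1/t)$. Then we show that for smaller $t/s$ it can be attained.

\begin{lemma}\label{lem:universal}
Let $\beta>\gamma$, $0<t\le1$ and $\cL=\log(e/t)$. Then
\[
V_t(s,z)\le C\cL\Big(\frac t{s\cL}\Big)^{\beta},\qquad z\in K,\quad 0<s\le t/\cL,\quad s<t.
\]
\end{lemma}
\begin{proof}
Fix $\beta_0\in(\gamma,\beta)$. Let $\Theta(\xi)$ be a branch of $-\log\varphi_z(\Psi(e^\xi))$ in the strip $0<\Re\xi<t$. It is univalent, $\Re\Theta=U>0$, and it induces an injective map modulo $2\pi i$. For $j\ge1$ divide $[0,2\pi)$ into $2^j\lceil1/t\rceil$ equal intervals, called the intervals of generation $j$. If $Q$ is one of them, with midpoint $\theta_Q$, put
\[
\xi_Q=2^{-j}t+i\theta_Q,\qquad r_Q=2^{-j}t\,|\Theta'(\xi_Q)|.
\]
Koebe's theorems, Harnack's inequality and \eqref{eq:mean} give the following.
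\begin{itemize}
\item[(a)] With sums over generation $j$, we have $\sum r_Q\le2\sum U(\xi_Q)\le C2^j$, and $V_t(s,z)\le C\sum r_Q$ for $2^{-j-1}t\le s\le2^{-j}t$.
\item[(b)] If $Q'$ is the parent of $Q$, then $|\Theta(\xi_Q)-\Theta(\xi_{Q'})|\le Cr_{Q'}$.
\item[(c)] The images $X_Q$ under $\Theta$ of the discs $|\xi-\xi_Q|<2^{-j}t/4$ are disjoint modulo $2\pi i$. Each has area at least $cr_Q^2$ and diameter at most $Cr_Q$.
\end{itemize}
Choose $p$ with $2^p\le2\cL<2^{p+1}$. For $s>2^{-p}t$ the claim follows from \eqref{eq:V}. So fix $j\ge p$ and put $d=j-p+1$. It suffices to prove that
\begin{align}\label{eq:cells}
\sum_{Q\text{ of generation }j}r_Q\le Cd^42^{d\beta_0}\cL,
\end{align}
because $d^42^{d\beta_0}\le C2^{d\beta}$ and $2^d\asymp t/(s\cL)$ for $s$ as in (a).

Each $Q$ of generation $j$ lies in a chain of $d$ nested intervals, ending with an interval of generation $p$. Let $B=B(Q)$ be a member of this chain for which $r_B$ is largest. By (b),
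\begin{align}\label{eq:chain}
|\Theta(\xi_{Q'})-\Theta(\xi_B)|\le Cd\,r_B\quad\text{for all }Q'\text{ in the chain}.
\end{align}
The $Q$ with $r_{B(Q)}<2^{-j}t$ contribute at most $2$ to \eqref{eq:cells}. Let $\mathcal B$ be the set of the intervals $B(Q)$ for the remaining $Q$. Then \eqref{eq:cells} follows from the two estimates
\begin{align}\label{eq:two}
\sum_{B\in\mathcal B}r_B\le Cd^2\cL,\qquad\sum_{Q:\,B(Q)=B}r_Q\le Cd^22^{d\beta_0}r_B.
\end{align}

For the first, group the $B\in\mathcal B$ according to the power of two $r$ with $r\le r_B<2r$. Let $T$ be the interval of generation $p$ that contains $B$. By \eqref{eq:chain}, $X_B$ lies within distance $Cdr$ of $\Theta(\xi_T)$. By (c), there are at most $Cd^2$ intervals $B$ for given $T$ and $r$. So the $B$ with $r\le U(\xi_T)$ contribute at most $Cd^2\sum_TU(\xi_T)\le Cd^2\cL$.

If $r>U(\xi_T)$, then $X_B\subset\{0<\Re\Theta<Cdr\}$. This strip has area $Cdr$ modulo $2\pi i$. Hence for given $r$ there are at most $Cd/r$ such $B$ altogether, and they contribute at most $Cd$. Since $2^{-j-1}t\le r\le C2^j$, the number of values of $r$ is at most $C(d+\cL)$. This proves the first estimate.

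For the second, we may assume that $B$ is $e\ge1$ generations above generation $j$; here $e\le d$. Put $\sigma=\Re\xi_B\le t/2$. Let $\kappa$ map $\{|w|>1\}\cup\{\infty\}$ conformally onto the strip $0<\Re\xi<2\sigma$, with $\kappa(\infty)=\xi_B$. For a suitable constant $b$ with $|b|=4r_B/\pi$, the function
\[
S=\frac{b}{\Theta\circ\kappa-\Theta(\xi_B)}
\]
belongs to $\Sigma$ up to an additive constant. For $Q\subset B$ we have $\Re\xi_Q=2^{-e}\sigma$ and $|\theta_Q-\theta_B|\le\pi\sigma$. So the points $w_Q=\kappa^{-1}(\xi_Q)$ satisfy $|w_Q|-1\asymp2^{-e}$ and $|\kappa'(w_Q)|\asymp\sigma$, and their mutual distances are at least $c2^{-e}$. If $B(Q)=B$, then by \eqref{eq:chain}
\[
r_Q\le C2^{-e}|(\Theta\circ\kappa)'(w_Q)|\le Cd^2r_B\,2^{-e}|S'(w_Q)|.
\]
By the distortion theorem and \eqref{def:gamma},
\[
\sum_Q2^{-e}|S'(w_Q)|\le C\int_{|w|=1+2^{-e}}|S'|\,|\d w|\le C2^{e\beta_0}.
\]
This completes the proof of \eqref{eq:two}.
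\end{proof}

The next domain is a thin ring with discs of $N$ different sizes attached, in a pattern resembling the Ford circles.

\begin{lemma}\label{lem:ring}
Let $N\ge1$ and $\varepsilon=100^{-N}/(40N)$. There are $t\in[2\pi\varepsilon,2\pi]$ and a conformal map $\psi$ of $\{1<|w|<e^t\}$ onto a domain $D$ with
\[
\{e^{-2\pi\varepsilon}<|\zeta|<1\}\subset D\subset\{e^{-2\pi}<|\zeta|<1\},
\]
such that $|\psi|=1$ on $|w|=e^t$ and
\[
\|w\psi'\|_s\ge ct/s\quad\text{for }t/(2N)\le s\le t/2.
\]
\end{lemma}
\begin{proof}
We work in the upper half of the cylinder $\C/\Z$ and pass to $\D$ by $z\mapsto e^{2\pi iz}$. This map is bi-Lipschitz for $0\le\Im z\le1$. Put $\delta=1/(2N)$ and $r_k=100^{-k}/4$ for $1\le k\le N$, so that $\varepsilon=\delta r_N/5$. For $x\in100^{-k}\Z/\Z$ consider the open disc of radius $r_k$ with centre $x+ir_k\sqrt{1-\delta^2}$. Call its part above the real axis a cap of generation $k$. Its base is a segment of length $2\delta r_k$.

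Discard this cap if $|x-x'|\le\delta r_j+3\sqrt{r_jr_k}$ for some $j<k$ and $x'\in100^{-j}\Z/\Z$. The proportion of discarded caps in generation $k$ is at most
\[
\sum_{j<k}\Big(\frac\delta2+\frac32\,10^{j-k}+100^{j-k}\Big)<\frac14+\frac16+\frac1{99}<\frac12.
\]
So the radii of the remaining caps add up to at least $N/8$. Up to height $2r_k$, a cap of generation $j$ has half-width at most $\delta r_j+2\sqrt{r_jr_k}$. Hence the remaining caps have disjoint closures. Their union with the strip $0<\Im z<\varepsilon$ is a doubly connected domain, and we let $D$ be its image in $\D$. This determines $t$, and $\psi$ up to rotation. The bounds for $t$ follow from the monotonicity of the modulus.

Let $y$ be the harmonic measure of the real axis in this domain. The image of $|w|=e^{\tau t}$ is the curve $\{y=\tau\}$. We must show that its length is at least $c/\tau$ for $\delta\le\tau\le1/2$.

In a cap of radius $r$, $y$ dominates the harmonic measure of the base. The latter equals $(\vartheta-\vartheta_0)/(\pi-\vartheta_0)$, where $\vartheta$ is the angle under which the base is seen and $\vartheta_0=\arcsin\delta$. Put
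\[
\vartheta_1=\vartheta_0+\tau(\pi-\vartheta_0)\le\min(5\tau,2\pi/3).
\]
On the vertical axis of the cap we then have $y>\tau$ below the height $\delta r\cot(\vartheta_1/2)\ge\delta r/(5\tau)$. At the ends of a horizontal chord of the cap above height $\varepsilon$ we have $y=0$. So $\{y=\tau\}$ meets every horizontal chord between the heights $\varepsilon$ and $\delta r/(5\tau)$. Its length in the cap is therefore at least $\delta r/(10\tau)$. Summing over the caps gives at least $1/(160\tau)$.
\end{proof}

We now place a welded copy of this ring along the boundary of any analytic region.

\begin{lemma}\label{lem:weld}
Let $0<\alpha\le1$, and let $\Psi_0\in\Sigma$ be univalent in a neighbourhood of $\{|w|\ge r_0\}$ for some $r_0<1$. For all large $n$ there are $\Psi_n\in\Sigma$, converging locally uniformly to $\Psi_0$, whose omitted sets $K_n$ satisfy
\[
\cE_n^\alpha(K_n)\ge cn^{-\alpha}\ell_\alpha(n).
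\]
The constant $c$ does not depend on $\Psi_0$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:ring} with $N=\lfloor\frac1{10}\log n\rfloor$. For large $n$ we have $\varepsilon\ge n^{-1/2}$. Put $q=\lceil nt\rceil\ge\sqrt n$ and $t'=t/q$. Then $1/2\le nt'\le1$.

Glue $\{|w|>1\}\cup\{\infty\}$ to $\D$ by identifying $w$ with $\psi(w)$. The result is a compact simply connected Riemann surface. Uniformizing it, we obtain univalent functions $W(w)=w+O(1)$ in $\{|w|>1\}$ and $\kappa$ in $\D$, with $\kappa(0)=0$ and $W=\kappa\circ\psi$ on the annulus.

The set omitted by $W$ is $\kappa(\D\setminus D)$, and it has capacity $1$. By Koebe's growth theorem it lies in the disc of radius $|\kappa'(0)|\varepsilon^{-2}$ about $0$. So $|\kappa'(0)|\ge1/n$, and by the same theorem this set contains the disc $|x|\le c/n$. Put $\varphi=\kappa^{-1}$. Since $|\varphi|<1$, we have $|\varphi'|\le Cn$ for $|x|\le c/(2n)$.

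The root transform $S(w)=W(w^q)^{1/q}$ belongs to $\Sigma$. It omits the disc of radius $(c/n)^{1/q}$ about $0$, and this radius tends to $1$. By the area theorem, $S(w)\to w$ locally uniformly. Hence $\Psi_n=\Psi_0\circ S$ is defined for large $n$, belongs to $\Sigma$ and tends to $\Psi_0$. Moreover, $K_n$ contains the image of $|x|=r_0$ under $\Psi_0$.

Let $h(w)=w^q\psi'(w^q)$ for $1<|w|\le e^{t'}$. Then $\|h\|_{t'}=1$, and $\|h\|_s\ge ct'/s$ for $t'/(2N)\le s\le t'/2$. Let $p$ be a polynomial. We have $\psi(w^q)=\varphi(S(w)^q)$, and $\varphi(x^q)$ is analytic inside the curves $S(\{|w|=e^s\})$, $0<s<t'$. Substituting $x=S(w)$ and shrinking the contour, we obtain
\[
|\langle(p\circ\Psi_n)h\rangle|=\Big|\frac1{2\pi i}\int_{|x|=r_0}p(\Psi_0(x))\,\varphi'(x^q)\,x^{q-1}\,\d x\Big|\le Cnr_0^q\,\|p\|_{K_n}\le\|p\|_{K_n}
\]
for large $n$. Lemma \ref{lem:lower} now gives
\[
\cE_n^\alpha(K_n)\ge cn^{-\alpha}\int_{1/(2N)}^{1/2}\tau^{\alpha-2}\,\d\tau\ge cn^{-\alpha}\ell_\alpha(n).\qedhere
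\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:worst}]
If $\alpha>1$, then \eqref{eq:V} gives $J_n^\alpha\le Cn^{-\alpha}$, and Theorem \ref{thm:order} proves the claim.

Let $\gamma<\beta<\alpha\le1$ and $\cL=\log(en)$. By \eqref{eq:V} and Lemma \ref{lem:universal}, for all $n\ge1$,
\begin{align}\label{eq:upper}
n^\alpha J_n^\alpha\le C\int_{1/\cL}^1\tau^{\alpha-2}\,\d\tau+C\cL^{1-\beta}\int_0^{1/\cL}\tau^{\alpha-\beta-1}\,\d\tau.
\end{align}
For $n\ge3$ this is at most $C\ell_\alpha(n)$. The matching lower bound follows from Lemma \ref{lem:weld} with $\Psi_0(w)=w$, and for small $n$ from $\cE_n^\alpha\ge n^{-\alpha}$.

To obtain a single continuum, regard $\cE_n^\alpha$ as a function on the compact metric space $\Sigma$. We claim that it is lower semicontinuous. It suffices to check this for $E_n(\sum_{k\le N}a_kF_k)$ with fixed coefficients and $N\ge n$. Let $\Psi_j\to\Psi$, and let the corresponding errors $E^{(j)}$ converge to a finite limit $E$. The error polynomials $p_j$ satisfy $|p_j(\Psi_j(w))|\le E^{(j)}|w|^N$. So a subsequence converges to a polynomial $p$ with $|p(\Psi(w))|\le E|w|^N$. This polynomial differs from $\sum a_kF_k$ by one of degree less than $n$, and $\|p\|_K\le E$. The claim follows.

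Thus, for every $m$, the set of $\Psi\in\Sigma$ with $\cE_n^\alpha>\frac c2n^{-\alpha}\ell_\alpha(n)$ for some $n\ge m$ is open. It is dense by Lemma \ref{lem:weld}, because the maps $R^{-1}\Psi(Rw)$ with $R>1$ are dense in $\Sigma$. By Baire's theorem these sets have a common point.

Finally, suppose that $\sup_K\cE_n^\alpha(K)<\infty$ for some $n$ and $\alpha>0$. For $\Psi\in\Sigma$ apply Lemma \ref{lem:lower} with $t=1/n$ to $h=w\Psi'/\|w\Psi'\|_t$. Here $\langle(p\circ\Psi)h\rangle=0$, and $\|w\Psi'\|_t$ is bounded on $\Sigma$. So $\int_0^{t/2}\|\Psi'\|_ss^{\alpha-1}\d s$ is bounded on $\Sigma$. Since $\|\Psi'\|_s$ is non-increasing, \eqref{def:gamma} holds with $\beta=\alpha$. Hence $\alpha\ge\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
Choose $\beta$ with $\gamma<\beta<\min(\alpha,1)$. By \eqref{eq:upper}, $\cE_1^\beta(K)\le C$. Let $p=\sum_{k=1}^Na_kF_k$. Then $H_k(p)\le(N/k)^\beta H_1(p)$ for all $k$. Since $a_0(p)=0$, it follows that
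\[
\|p\|_K\le2E_1(p)\le CN^\beta H_1(p).
\]
Truncating a Fourier series to an interval of length $N$ costs a factor $C\log2N$ in $L^\infty$. Therefore
\[
\Big\|\sum_{k=N}^{N'}a_kF_k\Big\|_K\le CN^\beta\log(2N)\,H_N\qquad(N\le N'\le2N),
\]
and the $N$-th Faber partial sum operator on $A(K)$ has norm at most $CN^\beta\log2N$.

The first bound shows that $f=\sum a_kF_k$ converges uniformly if $H_k=O(k^{-\alpha})$. Approximating $f$ by de la Vall\'ee Poussin means, we get
\[
E_n(f)\le3\,\cE_n^\alpha(K)\sup_kk^\alpha H_k.
\]
The second bound shows that every $f\in A(K)$ with $E_n(f)=O(n^{-\alpha})$ is the sum of its Faber series. As $H_n\le E_n$, the left side of \eqref{eq:classes} is always contained in the right side.

Now apply the Banach--Steinhaus theorem to the seminorms $n^\alpha E_n$ on the Banach space of sequences $(a_k)_{k\ge1}$ with $\sup_kk^\alpha H_k<\infty$. It shows that equality holds in \eqref{eq:classes} if and only if $\cE_n^\alpha(K)=O(n^{-\alpha})$. Theorems \ref{thm:order} and \ref{thm:worst} finish the proof.
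\end{proof}

\section{Upper Envelopes and the Reproducing Kernel}\label{sec:appl}
Let $T_n$ be the monic Chebyshev polynomial of $K$, and let
\[
L_n(z)=\sup\{|P(z)|:\ \deg P\le n,\ \|P\|_K\le1\}
\]
be the upper envelope. Pommerenke asked whether $\|T_n\|_K/\Capa(K)^n$ can be unbounded. The history of this question, including a report of an example for which no proof could be traced, is given in \cite{And17}. Theorem \ref{thm:hankel} shows that no such example exists.

\begin{corollary}
On every continuum, $\|T_n\|_K\le C\Capa(K)^n$ and $c\,e^{ng}\le L_n\le e^{ng}$ in $\C$.
\end{corollary}
\begin{proof}
Let $m=\lceil n/2\rceil$. By Theorem \ref{thm:hankel}, $E_m(F_n)\le C$. So there is a polynomial $P$ with $\|P\|_K\le C$ and $\deg(P-F_n)<m$. Its leading coefficient is $\Capa(K)^{-n}$, which gives the first bound. By the maximum principle,
\[
|P(\Psi(w))-w^n|\le(C+1)|w|^{n/2}.
\]
This gives the lower bound for $L_n$ where $e^{ng/2}\ge2(C+1)$. Elsewhere we use $L_n\ge1$. The upper bound is the Bernstein--Walsh inequality.
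\end{proof}

For the circular arc $A_\vartheta=\{e^{i\theta}:|\theta|\le\vartheta\}$, $0<\vartheta<\pi$, Eichinger \cite{Eic17} proved that $L_n(z)\sim e^{ng(z)}k(z,z)$ for $z\notin A_\vartheta$, where
\[
k(z,z)=\frac{2|\lambda|^2}{(\lambda+\overline\lambda)^2},\qquad\lambda=\Big(\frac{ze^{i\vartheta}-1}{z-e^{i\vartheta}}\Big)^{1/4},\quad|\arg\lambda|<\frac\pi4.
\]
The same kernel governs best approximation.

\begin{theorem}\label{thm:arc}
Let $f=\sum a_kF_k$ with $a_{k+1}/a_k\to1/w_0$, where $1<|w_0|<\infty$, and put $z_0=\Psi(w_0)$. On every continuum,
\begin{align}\label{eq:ratio}
E_n(f)\sim|a_nw_0^{n+1}\Psi'(w_0)|\;E_n\Big(\frac1{z_0-z}\Big).
\end{align}
If $K=A_\vartheta$, then
\[
E_n(f)\sim\frac{|a_n|}{(1-|w_0|^{-2})\,k(z_0,z_0)}\sim\frac{H_n(f)}{k(z_0,z_0)}.
\]
\end{theorem}
\begin{proof}
By \eqref{eq:faber}, the function $f_n=a_nw_0^{n+1}\Psi'(w_0)/(z_0-z)$ has Faber coefficients $a_nw_0^{n-k}$. In particular, $E_n(f_n)\ge|a_n|$. By Theorem \ref{thm:hankel} and dominated convergence,
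\[
E_n(f-f_n)\le C\sum_{k\ge n}\frac kn\,|a_k-a_nw_0^{n-k}|=o(|a_n|).
\]
This proves \eqref{eq:ratio}. In the same way, $H_n(f)\sim H_n(f_n)=|a_n|/(1-|w_0|^{-2})$.

Let $K=A_\vartheta$. By \cite[Theorem 4.1]{CERZ}, every positive continuous weight $v$ satisfies
\[
\min_{\deg Q\le n,\ Q(z_0)=1}\|vQ\|_K\sim\frac{|w_0|^{-n}}{k(z_0,z_0)}\exp\int\log v(x)\,\omega(z_0,\d x;\Omega).
\]
For $v=1/|z_0-z|$ the left side is $E_n(1/(z_0-z))$. The function
\[
\log\Big|\frac{(\Psi(w)-z_0)(1-\overline w_0w)}{w(w-w_0)}\Big|
\]
is bounded and harmonic for $|w|>1$ and has boundary values $-\log v$. Evaluating it at $w_0$, we find that the exponential equals $|w_0|/\big(|\Psi'(w_0)|(|w_0|^2-1)\big)$. It remains to insert this into \eqref{eq:ratio}.
\end{proof}

Our last application is the theorem of Faber and Lozinskii--Kharshiladze for arbitrary continua. It applies in particular to Lagrange interpolation at any nodes in $K$. We adapt the classical proof by averaging.

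\begin{corollary}
Every linear projection $\Pi$ of $A(K)$ onto the polynomials of degree at most $n$ satisfies $\|\Pi\|\ge c\log n$.
\end{corollary}
\begin{proof}
We may assume that $m=\lfloor n/4\rfloor\ge1$. Put
\[
f_\theta=\sum_{0<|j|\le m}\frac{e^{i(n+j)\theta}}jF_{n+j},\qquad
\Lambda_\theta(p)=\sum_k\Big(1-\rho\Big(\frac{|k-n|}m\Big)\Big)a_k(p)e^{-ik\theta}.
\]
The sums $\sum_{0<|j|\le m}w^j/j$ are uniformly bounded on $\T$. So Theorem \ref{thm:hankel} gives $E_{n-2m}(f_\theta)\le C$. The functional $\Lambda_\theta$ has norm at most $3$ and annihilates the polynomials of degree less than $n-2m$. Hence $|\Lambda_\theta(\Pi f_\theta)|\le C\|\Pi\|$. Since $a_k(\Pi F_k)$ is $1$ for $k\le n$ and $0$ for $k>n$, the mean of $\Lambda_\theta(\Pi f_\theta)$ over $\theta$ is $-\sum_{j=1}^m1/j$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] Theorem \ref{thm:order} includes the case $\alpha=\gamma$, but we do not know whether $\sup_K\cE_n^\gamma(K)$ is finite.
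\item[(ii)] The factor $2^j$ in Theorem \ref{thm:hankel} cannot be replaced by $2^{\beta j}$ with $\beta<1$, nor by any $b_j$ with $\sum2^{-j}b_j<\infty$. Such an inequality would give $\cE_n^1(K)\le C/n$ for all $K$, contrary to Theorem \ref{thm:worst}.
\item[(iii)] We have not tried to optimize the constant in Theorem \ref{thm:hankel}. It is at least $4$. Indeed, for the star $\{z:z^m\in[0,4]\}$ symmetry gives $F_{m-1}=T_{m-1}=z^{m-1}$, and so $E_{m-1}(F_{m-1})=4^{1-1/m}$.
\end{itemize}
\end{remark}

\end{document}
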